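# The classification of character sheaves on graded Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all character sheaves on an arbitrary cyclically graded reductive Lie algebra in terms of the bi-orbital ones, which are already known. They fall into series, and each series is in bijection with the simple modules of a Hecke algebra of a relative Weyl group. For a cuspidal series, this algebra is the endomorphism algebra of the nearby-cycle sheaf of Liu–Tsai–Vilonen–Xue. It is also the Yoneda algebra of the cohomology of homogeneous affine Springer fibres over degenerate double affine Hecke algebras. This Koszul duality gives a uniform formula for the exponents in the Hecke relations.

## 1. Introduction

### 1.1 Setting

Let $G$ be a connected reductive complex group and $\theta$ an automorphism with $\theta^m=1$. Let $\mathfrak g=\bigoplus_{i\in\mathbb Z/m}\mathfrak g_i$ be the resulting grading, and let $K$ be any group with $(G^\theta)^\circ\subset K\subset G^\theta$. Put $V=V_G=[\mathfrak g,\mathfrak g]\cap\mathfrak g_1$. We identify $V^*$ with $[\mathfrak g,\mathfrak g]\cap\mathfrak g_{-1}$ by the Killing form.

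A $K$-equivariant perverse sheaf on $V$ is *admissible* if all covectors in its singular support are nilpotent. A *character sheaf* is a simple admissible sheaf. It is *bi-orbital* if its support is also nilpotent. Character sheaves on $\mathfrak g_1$ are constant along the centre, so nothing is lost by using $V$.

For $m=1$, Lusztig's generalized Springer correspondence [Lu1, Lu2] lists the character sheaves with their supports and local systems. We treat arbitrary $m$.

### 1.2 Previous results

- Lusztig and Yun [LY] divided the character sheaves into blocks. Vasserot [Va] and Liu [Li1] matched each block with simple modules of a degenerate double affine Hecke algebra. This does not identify the supports or local systems of the character sheaves.
- Liu [Li2] showed that the bi-orbital sheaves are the summands of parabolic inductions of bi-orbital cuspidal sheaves, and related them to affine Hecke algebras at roots of unity. The bi-orbital cuspidal sheaves are classified in [LVX].
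- Liu, Tsai, Vilonen and Xue [LTVX] showed that the *cuspidal* character sheaves correspond to simple modules of the endomorphism algebras of certain nearby-cycle sheaves $\mathcal P_\chi$. They left the determination of these algebras open in general.
- Building on [Gr, GVX], these algebras have been computed case by case for stable gradings and for type I classical gradings [VX2, VX3, X3].
- Descriptions of *all* character sheaves were known for special families, such as $\mathbb Z$-gradings [Lu3], classical symmetric pairs (see [VX1, X1]) and some other classical gradings [X2].

### 1.3 The classification

Let $t\in V$ be semisimple and $M=Z_G(t)$. We call $\mathfrak d=\mathfrak z(\mathfrak m)\cap V$ a *flat*. Then $M=Z_G(\mathfrak d)$ and $\mathfrak m\cap V=\mathfrak d\oplus V_M$. The set $\mathfrak d^\circ$ of points of $\mathfrak d$ with centralizer $M$ is the complement of finitely many hyperplanes, the *walls*. Put $K_M=K\cap M$ and $N=N_K(\mathfrak d)$. The finite group $N/K_M$ acts freely on $\mathfrak d^\circ$.

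A *datum* is a pair $(\mathfrak d,B)$, where $B$ is a bi-orbital $K_M$-equivariant sheaf on $V_M$. Its *rank* is $\dim\mathfrak d$. Let $N_B\subset N$ be the stabilizer of the isomorphism class of $B$, and put $W=N_B/K_M$.

The pairs $(n,\beta)$, with $n\in N_B$ and $\beta:n_*B\to B$ an equivariant isomorphism, form a group containing $K_M$ as a normal subgroup. The quotient $\widetilde W$ is a central extension of $W$ by $\mathbb C^\times$. Put
$$\mathrm{Br}=\pi_1(\mathfrak d^\circ/W),\qquad \widetilde{\mathrm{Br}}=\mathrm{Br}\times_W\widetilde W .$$
Let $\mathcal A$ be the quotient of $\mathbb C[\widetilde{\mathrm{Br}}]$ in which each central element $c\in\mathbb C^\times$ equals the scalar $c^{-1}$. It is a twisted group algebra of $\mathrm{Br}$.

A finite-dimensional $\mathcal A$-module $L$ is a $\widetilde W$-equivariant local system on $\mathfrak d^\circ$, and $L\boxtimes B$ is $N_B$-equivariant. Up to a shift, it defines a perverse sheaf on $K\times^{N_B}(\mathfrak d^\circ\times V_M^{\rm nil})$. This space is a finite covering of the locally closed subset $X_{\mathfrak d}=K(\mathfrak d^\circ+V_M^{\rm nil})$ of $V$. Let $\mathrm{IC}(L,B)$ be the intermediate extension to $V$ of the direct image.

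The pointwise stabilizer $W_H$ of a wall $H$ is cyclic, of order $e_H\ge1$. A *braid reflection* around $H$ is a lift $T\in\widetilde{\mathrm{Br}}$ of a meridian. Here a meridian approaches a general point of $H$, turns around $H$ through the angle $2\pi/e_H$, and returns.

**Theorem A.** *For each datum and each braid reflection $T$ around a wall $H$, there is a canonical monic polynomial $p_T$ of degree $e_H$, with $p_T(0)\neq0$, which is the polynomial of a rank one datum for $Z_G(H)$. The algebras*
$$\mathcal H(\mathfrak d,B)=\mathcal A\big/\big(p_T(T)\big)_T$$
*have the following properties.*

1. *$\mathrm{IC}(L,B)$ is admissible if and only if $L$ is an $\mathcal H(\mathfrak d,B)$-module.*
2. *The map $L\mapsto \mathrm{IC}(L,B)$ gives a bijection*
$$\bigsqcup_{(\mathfrak d,B)/K}\operatorname{Irr}\mathcal H(\mathfrak d,B)\ \xrightarrow{\ \sim\ }\ \{\text{character sheaves on }V\}/\cong .$$
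3. *$\mathcal H(\mathfrak d,B)$ is a crossed product of $W/W^0$ with a Broué–Malle–Rouquier Hecke algebra of a normal reflection subgroup $W^0\subset W$. In particular, $\dim\mathcal H(\mathfrak d,B)=|W|$.*

We call the sheaves coming from one datum a *series*.

### 1.4 Cuspidal series and Koszul duality

Call a datum *cuspidal* if $\mathfrak z(\mathfrak m)_0=\mathfrak z(\mathfrak g)_0$ and $B$ is a sum of cuspidal sheaves for $K_M^\circ$. For connected $K$, these correspond to the nil-supercuspidal data $(\mathrm c,\chi)$ of [LTVX]. Namely, $\mathrm c=K(t+n)$, where $t\in\mathfrak d^\circ$ and $n$ is generic in the support of $B$, and $\chi$ is the local system given by $B$.

Each Lusztig–Yun block $\xi$ is attached to a reductive subgroup $\underline L\subset G$ carrying a cuspidal local system. Put $r_\xi=\dim Z(\underline L)$, and write $r(F)=r_\xi$ for a character sheaf $F$ in this block. For disconnected $K$, use any simple constituent of $F$ for $K^\circ$. The number $r(B)$ is defined using the reductive group $M$.

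Suppose $G$ is almost simple and simply connected. Then $\xi$ has a degenerate double affine Hecke algebra $\mathbf H_\xi$ of rank $r_\xi$, and each $F$ in the block gives a simple $\mathbf H_\xi$-module $E_F$ [Li1]. For a cuspidal datum put
$$E_\xi=\bigoplus_{L}E_{\mathrm{IC}(L,B)}\otimes L ,$$
summed over the simple $L$ with $\mathrm{IC}(L,B)$ in the block $\xi$. By [LTVX, §8 and Theorem 3.16], this is the $\chi$-multiplicity space in the cohomology of the homogeneous affine Springer fibre of type $\xi$ at $t+n$.

**Theorem B.** *Let $G$ be semisimple, $K$ connected and $(\mathfrak d,B)$ cuspidal. Write $\mathcal H=\mathcal H(\mathfrak d,B)$.*

1. *The sheaf $\mathcal P_\chi^\dagger$ of [LTVX] is $\mathrm{IC}(\mathcal H,B)$, and $\operatorname{End}(\mathcal P_\chi)\cong\mathcal H$. The cuspidal character sheaves are exactly those in the series of cuspidal data.*
2. *If $G$ is almost simple and simply connected, there is an algebra isomorphism*
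$$\mathcal H\ \cong\ \prod_\xi \operatorname{Ext}^\bullet_{\mathbf H_\xi}(E_\xi,E_\xi).$$

Dualities between these two kinds of algebras are anticipated in [VX2, TX]; compare also [SVV] in type A.

### 1.5 The Hecke relations

By Theorem A it suffices to describe the relations in rank one. There $\mathcal A=\mathbb C[T^{\pm1}]$, and we put $F_u=\mathrm{IC}(\mathbb C[T]/(T-u),B)$.

**Theorem C.** *Let $(\mathfrak d,B)$ have rank one, and put $e=|W|$ and $p=p_T$.*

1. *With $u$ running over the values for which $F_u$ is a character sheaf,*
$$p(X)=\prod_u (X-u)^{\,1+r(F_u)-r(B)} .$$
2. *After rescaling $T$, all roots of $p$ are $2e$-th roots of unity.*
3. *After rescaling the generators, either $p(X)=X^e-1$, or $p(X^{e'})=p'(X^e)$, where $p'$ is the polynomial of a rank one cuspidal datum for a Levi subgroup and $e'=\deg p'$.*

For a cuspidal datum, the roots are the eigenvalues of $T$ on the spaces $E_\xi$. So the relations of all series are governed by the monodromy of homogeneous affine Springer fibres.

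For example, for the Coxeter grading of $E_8$ the polynomial is $\Phi_1^9\Phi_2^5\Phi_3^3\Phi_4^2\Phi_5\Phi_6$, a product of cyclotomic polynomials [VX2]. Its exponents come from blocks of ranks $8,4,2,1,0,0$.

We do not tabulate the eigenvalues in the remaining exceptional and spin cases. Nor do we decide when the cocycle in Theorem A(3) is trivial.

**Method.** We show that admissibility can be tested in codimension one on $V/\!/K$ (§3), and we settle rank one with characteristic cycles (§4). The codimension two argument is inspired by Losev's treatment of the KZ functor [Lo]. Theorem A has an analogue for rational Cherednik algebras in [LS].

## 2. Slices and series

We use the following standard facts.

The singular support of an equivariant sheaf consists of commuting pairs $(x,y)\in V\times V^*$. Admissible sheaves form a Serre subcategory. They are the Fourier–Sato transforms of the equivariant perverse sheaves on the nilpotent cone of $V^*$ [KS, §5.5]. That cone has finitely many orbits [Vi], so there are finitely many character sheaves.

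Each character sheaf is equivariant for the square of the scaling action of $\mathbb C^\times$. It is constructible along the *strata* $K(\mathfrak d^\circ+O)$, where $O$ is a nilpotent $K_M$-orbit in $V_M$ [LTVX, Lemma 1.2, Proposition 2.5]. These statements pass from $K^\circ$ to $K$, because a simple $K$-equivariant sheaf is semisimple over $K^\circ$.

Let $q:V\to Q=V/\!/K$ be the quotient map. It is finite on each flat. Let $\mathfrak m^\flat$ be the set of $x\in\mathfrak m\cap V$ such that $\operatorname{ad}x$ is invertible on $\mathfrak g/\mathfrak m$. The map $K\times^{K_M}\mathfrak m^\flat\to V$ is étale. So shifted restriction to $\mathfrak m^\flat$ is exact and commutes with intermediate extension. A covector commuting with $x\in\mathfrak m^\flat$ lies in $\mathfrak m$. Hence an equivariant sheaf is admissible at $x$ if and only if its restriction is.

Comparing dimensions of centralizers shows that $q^{-1}q(\mathfrak d)\cap\mathfrak m^\flat=\mathfrak d^\circ\times V_M^{\rm nil}$. Therefore, up to a shift,
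$$\mathrm{IC}(L,B)|_{\mathfrak m^\flat}\cong\bigoplus_{n\in N/N_B}n_*(L\boxtimes B).\tag{2.1}$$

The construction of $\mathrm{IC}(L,B)$ and formula (2.1) make sense for any simple equivariant $B$ with nilpotent support. We allow such $B$ in the next lemma.

**Lemma 2.1.**

1. *The functor $L\mapsto\mathrm{IC}(L,B)$ is fully faithful and preserves surjections.*
2. *Every simple equivariant perverse sheaf constructible along the strata is $\mathrm{IC}(L,B)$ with $L$ simple. The pair $(\mathfrak d,B)$ is unique up to conjugacy, and $L$ is then unique.*
3. *For $L\ne0$, the sheaf $\mathrm{IC}(L,B)$ is admissible along $X_{\mathfrak d}$ if and only if $B$ is bi-orbital.*

*Proof.* A stratum has the form $K\times^N(\mathfrak d^\circ\times NO)$. A $K_M$-equivariant local system on $\mathfrak d^\circ\times NO$ decomposes canonically as $\bigoplus_\rho L_\rho\boxtimes\rho$. Here $\rho$ runs over the irreducible equivariant local systems on the $K_M$-orbits in $NO$.

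An $N$-equivariant structure permutes the summands. By Clifford theory, the category of equivariant local systems on the stratum is therefore the direct sum, over the $N$-orbits of sheaves $B=\mathrm{IC}(\rho)$, of the categories of finite-dimensional $\mathcal A$-modules. The sheaf $\mathrm{IC}(L,B)$ is the intermediate extension of the corresponding local system. This gives (1) and (2). Part (3) follows from (2.1). ∎

## 3. Admissibility is a condition in codimension one

Let $\mathcal M$ be a coherent $K$-equivariant algebraic $\mathcal D_V$-module. For an irreducible representation $\sigma$ of $K$, regard $\mathcal M_\sigma=\operatorname{Hom}_K(\sigma,\Gamma(V,\mathcal M))$ as a quasi-coherent sheaf on $Q$.

**Lemma 3.1.** *Let $U\subset Q$ be open. All covectors in the characteristic variety of $\mathcal M$ over $q^{-1}(U)$ are nilpotent if and only if $\mathcal M_\sigma|_U$ is coherent for every $\sigma$.*

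*Proof.* We may assume that $U$ is affine, and restrict everything to $q^{-1}(U)$. Choose a $K$-stable good filtration. The algebra $R=\mathbb C[q^{-1}(U)\times V^*]^K$ is finitely generated. It is graded by degree along $V^*$, with $R_0=\mathbb C[U]$. By Hilbert's theorem, $\operatorname{gr}\mathcal M_\sigma$ is a finite $R$-module.

Let $(x,y)$ be a commuting pair with $y$ nilpotent. The graded Jacobson–Morozov theorem gives a cocharacter $\lambda$ of $K$ for which $y$ has weight $2$ and the centralizer of $y$ has nonnegative weights. Hence $\lim_{c\to0}\lambda(c)(x,y)=(x_0,0)$ for some $x_0$ with $q(x_0)=q(x)$. So $R_{>0}$ vanishes at $(x,y)$.

If the characteristic variety is nilpotent, it follows that a power of $R_{>0}$ kills $\operatorname{gr}\mathcal M$. Then $\operatorname{gr}\mathcal M_\sigma$ is finite over $\mathbb C[U]$, and so is $\mathcal M_\sigma$.

Conversely, suppose each $\mathcal M_\sigma$ is finite over $\mathbb C[U]$. Then its filtration stabilizes, so $\operatorname{gr}\mathcal M_\sigma$ is bounded. Thus the homogeneous elements of $\mathbb C[V^*]^K$ of positive degree act locally nilpotently on $\operatorname{gr}\mathcal M$. They therefore vanish on its support. ∎

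**Proposition 3.2.** *Let $Z'\subset q(\mathfrak d)$ be closed of codimension at least two in $q(\mathfrak d)$. If $\mathrm{IC}(L,B)$ is admissible outside $q^{-1}(Z')$, then it is admissible.*

*Proof.* Let $\mathcal M$ be the corresponding regular holonomic module, and let $\iota:U=Q\setminus Z'\to Q$ be the inclusion. By Lemma 3.1, each $\iota^*\mathcal M_\sigma$ is coherent.

Every component of the stratum of $\mathrm{IC}(L,B)$ maps onto $q(\mathfrak d^\circ)$. An intermediate extension therefore has no nonzero submodule supported over a proper closed subset of $q(\mathfrak d)$. It follows that $\mathcal M_\sigma$ embeds in $\iota_*\iota^*\mathcal M_\sigma$. It also follows that the only possible associated point of $\mathcal M_\sigma$ is the generic point of $q(\mathfrak d)$.

Grothendieck's finiteness theorem [EGA, §5.11] says that, for $\mathcal G$ coherent on $U$, the sheaf $\iota_*\mathcal G$ is coherent if $Q\setminus U$ meets the closure of each associated point of $\mathcal G$ in codimension at least two. So $\iota_*\iota^*\mathcal M_\sigma$ is coherent, and hence so is $\mathcal M_\sigma$. Now apply Lemma 3.1 with $U=Q$. ∎

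## 4. Rank one

Let $(\mathfrak d,B)$ be a datum of rank one, so that $W=\mu_e$. Fix a braid reflection $T$.

**Theorem 4.1.** *There is a monic polynomial $p$ of degree $e$, with $p(0)\ne0$, such that $\mathrm{IC}(L,B)$ is admissible if and only if $p(T)L=0$.*

Choose a homogeneous $\varphi\in\mathbb C[V]^K$ of positive degree which is nonzero on $\mathfrak d$. Its degree is $D=ke$ for an integer $k$. Let $j:\{\varphi\ne0\}\to V$ be the inclusion, and put
$$L_{u,n}=\mathbb C[T]/(T-u)^n,\qquad \mathcal K_u=j^*F_u,\qquad J_u=j_*\mathcal K_u .$$
The functors $j_*$ and $j_!$ are exact, since $j$ is affine. If $\mathcal L$ is a local system on $\mathbb C^\times$ with monodromy $g$, then $\mathcal K_u\otimes\varphi^*\mathcal L$ corresponds to the module on which $T$ acts by $ug^k$.

Let $\psi$ denote perverse nearby cycles for $\varphi$. Let $\Psi_u$ be the unipotent part of $\psi\mathcal K_u$, and let $\varepsilon$ be the logarithm of its monodromy. Decomposing by eigenvalues gives
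$$\psi\mathcal K_1\cong\bigoplus_{v\in\mathbb C^\times}\Psi_{v^k}=\bigoplus_{u\in\mathbb C^\times}\Psi_u^{\oplus k}.\tag{4.1}$$

The kernel and cokernel of $j_!\to j_*$ are the kernel and cokernel of $\varepsilon$ on unipotent nearby cycles [Be]. In particular, $j_!\mathcal K_u$ and $J_u$ have the same class in the Grothendieck group. Applying the same fact to $\mathcal K_u$ twisted by a unipotent Jordan block gives
$$0\to \mathrm{IC}(L_{u,n},B)\to j_*j^*\mathrm{IC}(L_{u,n},B)\to\Psi_u/\varepsilon^n\Psi_u\to0.\tag{4.2}$$

For an equivariant perverse sheaf $F$, let $\ell(F)$ be the number of its non-admissible composition factors. Let $Z(F)$ be the part of its characteristic cycle formed by the components not contained in $V\times(V^*)^{\rm nil}$. Both are additive, and both vanish exactly on admissible sheaves.

Put $\mathfrak d^*=\mathfrak z(\mathfrak m)\cap V^*$. This line is dual to $\mathfrak d$, and it is a flat of $V^*$.

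**Lemma 4.2.** *The cycle $Z(J_u)$ is independent of $u$, and $Z(\psi\mathcal K_1)=D\cdot Z(J_u)$. The semisimple part of every covector in the singular support of $J_u$ lies in $K\mathfrak d^*$.*

*Proof.* By (2.1), $\mathrm{CC}(\mathcal K_u)=\sum_Sm_S[\overline{T^*_SV}]$ over $\{\varphi\ne0\}$, with $m_S$ independent of $u$. Here $S=K(\mathfrak d^\circ+O)$, and the conormal vectors to $O$ in $V_M$ are nilpotent because $B$ is admissible.

Let $\Gamma_S$ be the closure in $V\times V^*\times\mathbb C$ of
$$\{(x,y,s): x\in S,\ y\in T^*_{S,x}V+s\,d\varphi_x/\varphi(x)\}.$$
Ginzburg's formulas [Gi, Theorems 3.2 and 5.5] state that
$$\mathrm{CC}(J_u)=\sum_S m_S\operatorname{div}(s|_{\Gamma_S}),\qquad \mathrm{CC}(\psi\mathcal K_u)=\sum_S m_S\operatorname{div}(\varphi|_{\Gamma_S}).$$
Since $S$ is conical, Euler's identity gives $\langle x,y\rangle=Ds$ on $\Gamma_S$. So $\Gamma_S$ embeds in $V\times V^*$, as the relative conormal variety of $\varphi|_S$.

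Take $x=t+n$ with $t\in\mathfrak d^\circ$ and $n\in O$. A covector $y$ in the displayed set annihilates $[\mathfrak g_0,x]$. Hence $y=\eta+\nu$, where $\eta\in\mathfrak d^*$ and $\nu\in V_M^*$ is conormal to $O$. As $\nu$ is nilpotent, $\eta$ is the semisimple part of $y$. Also $\langle x,y\rangle=\langle t,\eta\rangle$, because $O$ is conical.

Choose a homogeneous $\varphi'\in\mathbb C[V^*]^K$ of degree $D'>0$ which is nonzero on $\mathfrak d^*$. Since $\mathfrak d$ and $\mathfrak d^*$ are dual lines, there is a constant $c\ne0$ such that
$$\varphi(x)^{D'}\varphi'(y)^D=c\,s^{DD'}\quad\text{on }\Gamma_S .$$
The condition that the semisimple part of $y$ lie in $K\mathfrak d^*$ is closed, so it holds on all of $\Gamma_S$. Thus, on $\Gamma_S$, the covector $y$ is non-nilpotent exactly where $\varphi'(y)\neq0$. On that open set the identity above gives $\operatorname{div}\varphi=D\operatorname{div}s$. ∎

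**Lemma 4.3.** *$\ell(J_u)=1$ for every $u$.*

*Proof.* The sheaf $J_u$ is monodromic. Let $\widehat J_u$ be its Fourier–Sato transform. By Lemma 4.2 it is supported on $X_{\mathfrak d^*}\cup(V^*)^{\rm nil}$. The number $\ell(J_u)$ counts the composition factors of $\widehat J_u$ with non-nilpotent support.

Fix $0\ne\eta\in\mathfrak d^*$. Let $\operatorname{Res}$ denote shifted restriction to the set of elements of $V^*$ with semisimple part $\eta$. The group $Z_K(\eta)$ has finitely many orbits on this set.

The strata of $X_{\mathfrak d^*}$ are orbits of $K\times\mathbb C^\times$. By Lemma 2.1, each of the composition factors above is therefore $\mathrm{IC}(L',B')$ for the flat $\mathfrak d^*$. The module $L'$ is simple over a Laurent polynomial ring, so $\dim L'=1$. By (2.1), the restriction of such a factor is the multiplicity-free sum of one $N_K(\mathfrak d^*)$-orbit of simple sheaves. Hence the class $[\operatorname{Res}\widehat J_u]$ in the $Z_K(\eta)$-equivariant Grothendieck group is a sum of exactly $\ell(J_u)$ such orbit sums.

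This class is independent of $u$. To see this, replace $J_u$ by $j_!\mathcal K_u$, and cut $\{\varphi\neq0\}$ into $\varphi^{-1}(\mathbb R_{>0})$ and its complement. A rank one local system on $\mathbb C^\times$ is trivial on $\mathbb R_{>0}$ and on its complement. So $j_!\mathcal K_u$ lies in a triangle of equivariant, $\mathbb R_{>0}$-conic, $\mathbb R$-constructible complexes whose other two terms do not depend on $u$. Now apply the Fourier–Sato transform and $\operatorname{Res}$ to this triangle.

Thus $\ell(J_u)$ is constant. By (4.1), $\Psi_u=0$ for all but finitely many $u$, and then $J_u=F_u$ is simple. The $F_u$ are pairwise non-isomorphic, so only finitely many are admissible. The constant is therefore $1$. ∎

*Proof of Theorem 4.1.* Put $a_u=\ell(\Psi_u)$. By (4.2) there are surjections
$$J_u\twoheadrightarrow\Psi_u/\varepsilon\Psi_u\twoheadrightarrow\varepsilon\Psi_u/\varepsilon^2\Psi_u\twoheadrightarrow\cdots .$$
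Since $J_u$ has only one non-admissible factor, it follows that
$$\ell(\Psi_u/\varepsilon^n\Psi_u)=\min(n,a_u),\qquad Z(\Psi_u)=a_uZ(J_u).\tag{4.3}$$

The middle term of (4.2) has $\ell=n$. So $\mathrm{IC}(L_{u,n},B)$ is admissible if and only if $n\le a_u$. Every $L$ is a sum of Jordan blocks, so $p=\prod_u(X-u)^{a_u}$ has the required property.

By (4.1), (4.3) and Lemma 4.2, we have $k\,(\sum_u a_u)\,Z(J_1)=D\,Z(J_1)$. Since $Z(J_1)\neq0$, this gives $\deg p=D/k=e$. ∎

We record a consequence of (4.3):
$$a_u=\min\{n\ge0:\ \varepsilon^n\Psi_u\text{ is admissible}\}.\tag{4.4}$$

## 5. Proof of Theorem A

### 5.1 The polynomials

Let $H$ be a wall, and put $G_H=Z_G(H)$ and $K_H=K\cap G_H$. The space $\mathfrak z(\mathfrak g_H)\cap V$ contains $H$ and is properly contained in $\mathfrak d$. So $H$ is a flat, and $\mathfrak d=H\oplus\mathfrak d_H$ with $\mathfrak d_H=\mathfrak d\cap V_{G_H}$. The pair $(\mathfrak d_H,B)$ is a rank one datum for $(G_H,K_H)$, with group $W_H$.

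Let $s_H$ be the generator of $W_H$ with determinant $\exp(2\pi i/e_H)$. A lift $\tilde s\in\widetilde W$ of $s_H$ specifies a braid reflection for this rank one datum. Theorem 4.1 then gives a polynomial $p_{H,\tilde s}$. Rescaling $\tilde s$ rescales the roots. Transport of structure gives
$$p_{wH,\ \tilde w\tilde s\tilde w^{-1}}=p_{H,\tilde s}\qquad(\tilde w\in\widetilde W\text{ with image }w\in W).\tag{5.1}$$
For a braid reflection $T$ around $H$ with image $\tilde s$, put $p_T=p_{H,\tilde s}$.

### 5.2 Parts (1) and (2)

By Lemma 2.1, $\mathrm{IC}(L,B)$ is admissible over $q(\mathfrak d^\circ)$. We examine it over the sets $q(H^\circ)$.

The projection $V\times_Q(\mathfrak d/W)\to V$ is finite, and the open subset of its source lying over $\mathfrak d^\circ/W$ is $K\times^{N_B}(\mathfrak d^\circ\times V_M^{\rm nil})$. Finite direct images commute with intermediate extension. So $\mathrm{IC}(L,B)$ is the direct image of the intermediate extension of $L\boxtimes B$ to this fibre product.

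Let $\Omega$ be a small analytic neighbourhood in $Q$ of a point of $\bigcup_Hq(H^\circ)$. Each preimage of this point in $\mathfrak d/W$ is the class of some $t\in H^\circ$ for some wall $H$. The preimage of $\Omega$ is a disjoint union of neighbourhoods of these classes. So $\mathrm{IC}(L,B)|_{q^{-1}\Omega}$ is a direct sum with one summand for each class.

Fix such a $t$. Luna's slice theorem identifies $q^{-1}\Omega$ with $K\times^{K_H}(\Delta\times U)$, after shrinking $\Omega$. Here $\Delta$ is a ball around $t$ in $H$, and $U$ is a neighbourhood of the nilpotent cone in $V_{G_H}$. Near the class of $t$, the space $\mathfrak d/W$ is $\Delta\times(\mathfrak d_H/W_H)$. The summand belonging to $t$ therefore corresponds, up to a shift, to
$$\mathbb C_\Delta\boxtimes\mathrm{IC}\big(L|_{\mathbb C[T^{\pm1}]},B\big)\big|_U .$$
Here $T$ is a braid reflection around $H$, and the second factor is formed for $(G_H,K_H)$.

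That factor is monodromic, so it is admissible on $U$ if and only if it is admissible everywhere. By Theorem 4.1, this happens exactly when $p_T(T)L=0$.

Hence the relations hold on $L$ if and only if $\mathrm{IC}(L,B)$ is admissible over $q(\mathfrak d^\circ)\cup\bigcup_Hq(H^\circ)$. The complement of this set in $q(\mathfrak d)$ is closed of codimension at least two. Proposition 3.2 now gives (1). Part (2) follows from (1) and Lemma 2.1.

### 5.3 Part (3)

An element $w\in W$ with $wH=H$ commutes with $s_H$. The commutators $[\tilde w,\tilde s]$ of lifts of such $w$ with a lift of $s_H$ form a finite subgroup $\mu_{k_H}\subset\mathbb C^\times$. By (5.1), the roots of $p_{H,\tilde s}$, with their multiplicities, are stable under $\mu_{k_H}$. So $k_H$ divides $e_H$, and $p_{H,\tilde s}$ is a polynomial in $X^{k_H}$.

Let $W^0$ be the normal subgroup generated by all the $s_H^{k_H}$. The product of the equations of the walls in the $W$-orbit of $H$ is a semi-invariant. Its character is $\det^{-1}$ on $W_{H'}$ for $H'$ in this orbit, and is trivial on the other $W_{H'}$. On $W^0$ it takes values in $\mu_{e_H/k_H}$. Hence $W^0\cap W_H=\langle s_H^{k_H}\rangle$.

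Put $Y=\mathfrak d/W^0$, an affine space of dimension $d=\dim\mathfrak d$. Put $Y^\circ=\mathfrak d^\circ/W^0$, $\Sigma=Y\setminus Y^\circ$ and $\mathrm{Br}^0=\pi_1(Y^\circ)$. The elements $T^{k_H}$ lift the meridians of the hypersurface $\Sigma$. So the relations lie in the twisted group algebra $\mathcal A^0$ of $\mathrm{Br}^0$, and by (5.1) they are permuted by conjugation. It follows that $\mathcal H(\mathfrak d,B)$ is a crossed product of $W/W^0$ with $\mathcal H^0=\mathcal A^0/(p_T(T))_T$.

We claim that the central extension splits over $\mathrm{Br}^0$. Its class lies in
$$H^2(\mathrm{Br}^0,\mathbb C^\times)\subset H^2(Y^\circ,\mathbb C^\times)=\operatorname{Hom}(H_2(Y^\circ,\mathbb Z),\mathbb C^\times).$$
Since $Y$ is an affine space, $H_2(Y^\circ)\cong H_c^{2d-2}(Y^\circ)\cong H_c^{2d-3}(\Sigma)$. Let $\Sigma^\circ\subset\Sigma$ be the image of $\bigcup H^\circ$. It is smooth, and its complement has dimension at most $d-2$. Thus $H_1(\Sigma^\circ)\cong H_c^{2d-3}(\Sigma^\circ)$ surjects onto $H_2(Y^\circ)$.

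In other words, $H_2(Y^\circ)$ is generated by the tori that are tubes over loops in $\Sigma^\circ$. On such a torus the class evaluates to a commutator $[\tilde w,\tilde s^{k_H}]$ with $wH=H$. This commutator is $1$ by the definition of $k_H$. The claim follows.

So $\mathcal H^0$ is the quotient of $\mathbb C[\mathrm{Br}^0]$ by one relation of degree $e_H/k_H$ for each conjugacy class of meridians. Each component of $\Sigma$ has a global equation, so $\mathrm{Br}^0$ has characters with arbitrary values on these classes. Twisting by such a character, we can make every linear relation say that a meridian equals $1$.

These linear relations turn $\mathrm{Br}^0$ into the braid group of $W^0$. The remaining relations define a Hecke algebra of $W^0$ in the sense of [BMR]. It has dimension $|W^0|$ by the freeness theorem for these algebras (see [Et]). ∎

## 6. Proof of Theorem B

### 6.1 Part (1)

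Put $P=\mathcal P_\chi^\dagger$, and recall that $\dagger$ is an anti-equivalence. We use the following statements of [LTVX, Theorem 3.8, Remark 3.9, Theorem 3.16, Corollary 3.17], taking their Verdier duals where needed.

- $P$ is admissible, and is the intermediate extension of a local system on the stratum containing $\mathrm c$.
- $\operatorname{Hom}(P,F[i])=0$ for $i\ne0$ and $F$ admissible.
- For a character sheaf $F$, the dimension of $\operatorname{Hom}(P,F)$ is the multiplicity of $\chi$ in $F|_{\mathrm c}$.
- The simple quotients of the various $P$ are exactly the cuspidal character sheaves.

All simple quotients of $P$ are therefore in the series of $(\mathfrak d,B)$. By the proof of Lemma 2.1 and by Theorem A, $P=\mathrm{IC}(L_P,B)$ for an $\mathcal H$-module $L_P$. This module is projective, because $P$ is projective and $\mathrm{IC}$ is fully faithful and preserves surjections.

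For each simple $\mathcal H$-module $L$ we have $\dim\operatorname{Hom}(L_P,L)=\dim L$. Hence $L_P\cong\mathcal H$, and $\operatorname{End}(\mathcal P_\chi)=\operatorname{End}(P)^{\rm op}\cong\mathcal H$. The simple quotients of $P$ are the whole series, which gives the last assertion. ∎

### 6.2 Part (2)

Let $\mathbf S$ be the direct sum of all character sheaves, and put $A=\operatorname{Ext}^\bullet_K(\mathbf S,\mathbf S)=\prod_\xi A_\xi$. This algebra is nonnegatively graded, and $A^0$ is semisimple. It is finite over the central subalgebra given by $H_K^\bullet(\mathrm{pt})$.

**Formality.** By Fourier transform, $A$ can be computed on the nilpotent cone of $V^*$. There the simple sheaves are pointwise pure [LY, II, §12], and the equivariant cohomology of each orbit is pure. Filtering by orbits shows that $A^i$ is pure of weight $i$, once each simple sheaf is normalized to have weight zero.

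Purity implies formality [BF, §6.5]. Thus $R\operatorname{Hom}(-,\mathbf S)$ gives a fully faithful contravariant functor from the triangulated category generated by the character sheaves to the derived category of dg modules over $(A,d=0)$.

Let $F$ be a cuspidal character sheaf. Its projective cover $P_F$ is a summand of some $P$ as in §6.1. So the dg module $C$ attached to $P_F$ has cohomology only in degree zero, and this cohomology is the simple $A$-module $S_F$ belonging to $F$.

In fact $C$ is quasi-isomorphic to $S_F$. To see this, choose an $A^0$-stable complement $C'$ to the boundaries in $C^0$. Then $C'\oplus C^{>0}$ is a quasi-isomorphic dg submodule of $C$. An $A^0$-linear projection of $C'$ onto its cycles maps this submodule quasi-isomorphically onto $S_F$.

Now totalize a minimal graded projective resolution of $S_F$. For cuspidal $F'$, this identifies $\operatorname{Hom}(P_{F'},P_F[i])$ with the part of $\operatorname{Ext}_A^\bullet(S_F,S_{F'})$ of total degree $i$. These groups vanish for $i\neq0$, so
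$$\operatorname{Ext}_A^\bullet(S_F,S_{F'})\cong\operatorname{Hom}(P_{F'},P_F).\tag{6.1}$$
The products agree up to the usual sign $(-1)^{ab}$ on $\operatorname{Ext}^a\times\operatorname{Ext}^b$. Multiplying $\operatorname{Ext}^a$ by $(-1)^{a(a-1)/2}$ removes this sign.

**Passage to $\mathbf H_\xi$.** As a vector space, $\mathbf H_\xi=\mathbb CW_\xi\otimes\mathsf S$. Here $W_\xi$ is an affine Weyl group acting on an affine space of dimension $r_\xi$, and $\mathsf S$ is the ring of polynomial functions on that space. For a simple affine root $\alpha$ and $f\in\mathsf S$, the cross relation is
$$s_\alpha f-s_\alpha(f)s_\alpha=c_\alpha\,(f-s_\alpha(f))/\alpha ,$$
with scalar parameters $c_\alpha$.

Let $\mathcal O$ be the category of finitely generated $\mathbf H_\xi$-modules that are locally finite over $\mathsf S$. Liu [Li1, §9; see also Li2] proved that a direct summand $\mathcal O_\lambda$ of $\mathcal O$ is equivalent to the category of finite-dimensional $A_\xi$-modules killed by $A^{\ge n}$ for some $n$. Under this equivalence, $E_F$ corresponds to $S_F$. The finite-dimensional $E_F$ are exactly those with $F$ cuspidal [LTVX, Proposition 8.3].

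On both sides, Ext groups in the subcategory agree with Ext groups of arbitrary modules. For $A_\xi$ this follows from the Artin–Rees lemma. For $\mathbf H=\mathbf H_\xi$, each object of $\mathcal O$ is a quotient of a finite sum of modules $\mathbf H/\mathbf HI$, where $I\subset\mathsf S$ has finite codimension. For $E\in\mathcal O$ and $i>0$,
$$\varinjlim_n\operatorname{Ext}^i_{\mathbf H}(\mathbf H/\mathbf HI^n,E)=H^i_I(E)=0 .$$
So every class of positive degree is killed by a surjection within $\mathcal O$, which gives the comparison.

Therefore
$$\operatorname{Ext}^i_{\mathbf H_\xi}(E_F,E_{F'})\cong\operatorname{Ext}_A^i(S_F,S_{F'})\tag{6.2}$$
for $F,F'$ in the block $\xi$, compatibly with products. Since $P=\bigoplus_LP_{\mathrm{IC}(L,B)}^{\oplus\dim L}$, part (2) follows from (6.1), (6.2) and part (1). ∎

## 7. Proof of Theorem C

### 7.1 The cuspidal case

**Lemma 7.1.** *Let $\mathbf H=\mathbf H_\xi$ have rank $r\geq1$, and let $E$ be a finite-dimensional simple module. Then:*

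1. *$\operatorname{Ext}^2_{\mathbf H}(E,E)\ne0$;*
2. *$\operatorname{Ext}^i_{\mathbf H}(E,-)=0$ for $i>2r$, and $\operatorname{Ext}^{2r}_{\mathbf H}(E,E')\neq0$ for some finite-dimensional simple module $E'$.*

*Proof.* (1) Replacing each $c_\alpha$ by $(1+h)c_\alpha$ gives a flat deformation of $\mathbf H$ over $\mathbb C[h]/h^2$. If $\operatorname{Ext}^2(E,E)=0$, then $E$ lifts to a module over it that is free over $\mathbb C[h]/h^2$.

On this lift, the relation $\alpha+s_\alpha\alpha s_\alpha=2(1+h)c_\alpha s_\alpha$ gives $\operatorname{tr}\alpha=(1+h)c_\alpha\operatorname{tr}s_\alpha$. Some linear combination $\sum n_\alpha\alpha$ of the simple affine roots equals $1$. Hence
$$\dim E=(1+h)\sum_\alpha n_\alpha c_\alpha\operatorname{tr}s_\alpha .$$
The traces of the involutions $s_\alpha$ are integers, so this is impossible.

(2) Filter $\mathbf H$ by degree in $\mathsf S$. Then $\operatorname{gr}\mathbf H$ is the crossed product of a finite group with the ring of functions on the cotangent bundle of an $r$-dimensional torus. So $\mathbf H$ is noetherian, of global dimension at most $2r$.

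The group $\operatorname{Ext}^i_{\operatorname{gr}\mathbf H}(\operatorname{gr}E,\operatorname{gr}\mathbf H)$ vanishes for $i\ne2r$. For $i=2r$ it is nonzero and finite-dimensional. By the spectral sequence of the filtration, $E^\vee=\operatorname{Ext}^{2r}_{\mathbf H}(E,\mathbf H)$ is a nonzero finite-dimensional right module. We have $\operatorname{Ext}^{2r}_{\mathbf H}(E,E')=E^\vee\otimes_{\mathbf H}E'$. Take $E'$ dual to a simple quotient of $E^\vee$. ∎

**Proposition 7.2.** *Theorem C(1) holds if $K$ is connected and the datum is cuspidal.*

*Proof.* Let $F=F_u$ be a character sheaf and $a=a_u$. Here $r(B)=\dim\mathfrak z(\mathfrak g)_0$, by [Li2, Theorem A].

We first reduce to $G$ almost simple and simply connected. Replacing $G$ by the simply connected cover of its derived group changes neither $a$ nor $r(F)-r(B)$. Then $F$ is an external product over the $\theta$-orbits of simple factors. All its factors but one are bi-orbital cuspidal, and these have $r=0$. Finally, if $\theta$ permutes $b$ simple factors cyclically, then $(K,V)$ and its spiral inductions are those of $\theta^b$ acting on one factor.

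We must now show that $a=1+r$, where $r=r(F)$. By Theorem B(1), $P_F=\mathrm{IC}(L_{u,a},B)$. By Lemma 2.1, (6.1) and (6.2),
$$\operatorname{Ext}^\bullet_{\mathbf H_\xi}(E_F,E_F)\cong\mathbb C[X]/(X^a),$$
and $\operatorname{Ext}^\bullet(E_F,E')=0$ for every other finite-dimensional simple $E'$ in $\mathcal O_\lambda$. The same vanishing holds for $E'$ outside $\mathcal O_\lambda$, since $\mathcal O_\lambda$ is a direct summand of $\mathcal O$.

If $r=0$, then $\mathbf H_\xi=\mathbb C$ and $a=1$. Suppose $r\ge1$. By Lemma 7.1, the graded algebra above has top degree $2r$ and is nonzero in degree $2$.

It vanishes in degree $1$. Indeed, all its classes have total degree zero, so $\operatorname{Ext}_A^1(S_F,S_F)$ is dual to the summand $\operatorname{Ext}^1_K(F,F)$ of $A^1$. This summand is zero: after Fourier transform, a self-extension of $F$ is the intermediate extension of an equivariant local system on one orbit, and such local systems are semisimple.

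A connected graded algebra isomorphic to $\mathbb C[X]/(X^a)$ has a single homogeneous generator. Here its degree must be $2$. Hence $2(a-1)=2r$. ∎

### 7.2 The general case

Use the notation of §4. Let $\mathcal L_v$ be the rank one local system on $\mathbb C^\times$ with monodromy $v$. For a character sheaf $F$ in our series, put $F(v)=j_{!*}(j^*F\otimes\varphi^*\mathcal L_v)$. Let $a(F,v)$ be the integer (4.4) for $j^*F(v)$. It does not depend on the equivariant structure. If $T$ is scaled so that $F=F_1$, then $F(v)=F_{v^k}$, and so
$$p(X^{D/e})=\prod_v(X-v)^{a(F,v)},\qquad \sum_va(F,v)=D.\tag{7.1}$$

Twisting by $\varphi^*\mathcal L_v$ multiplies the monodromy along scaling orbits by $v^D$. For a character sheaf this monodromy has square $1$. So every root $u=v^k$ of $p$ satisfies $u^{2e}=1$. This proves (2).

The simple constituents of $F$ for $K^\circ$ are conjugate. They have the same invariants $a$ and $r$ as $F$, and their bi-orbital sheaves are conjugate to constituents of $B$. By (7.1), we may therefore assume that $K$ is connected when proving (1) and (3).

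**The Levi subgroup.** Let $B_0$ be a simple constituent of $B$ for $K_M^\circ$. By [Li2, Theorem C], a shift of $B_0$ is a summand of the parabolic induction of a bi-orbital cuspidal sheaf $C$ on $\mathfrak m'\cap V_M$. Here $M'$ is a $\theta$-stable Levi factor of a $\theta$-stable parabolic subgroup of $M$. Since $C$ is bi-orbital, $\mathfrak z(\mathfrak m')\cap V_M=0$. Hence $\mathfrak z(\mathfrak m')\cap V=\mathfrak d$.

Choose a generic cocharacter $\lambda$ of $(Z(M')^\theta)^\circ$ defining this parabolic subgroup of $M$. It also defines a parabolic subgroup $\mathsf P\subset G$, with Levi factor $G'$. Put $V'=\mathfrak g'\cap V$ and $\mathsf P_0=\mathsf P\cap K$. Then $G'\cap M=M'$ and $\mathfrak z(\mathfrak g')_0=\mathfrak z(\mathfrak m')_0$.

There are two cases.

- If $\mathfrak d$ is central in $\mathfrak g'$, then $G'=M'$. Take $F'=\mathbb C_{\mathfrak d}[1]\boxtimes C$. Then $a(F',v)$ is $1$ if $v^D=1$, and is $0$ otherwise.
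- Otherwise $V'=V_{G'}$. For each simple $K_{M'}$-equivariant sheaf $\widetilde C$ lying over $C$, the pair $(\mathfrak d,\widetilde C)$ is a cuspidal datum of rank one for $G'$. For each $\widetilde C$, take a character sheaf $F'$ in its series.

In both cases $\sum_va(F',v)=D$.

**The series of $B$ occurs in an induced sheaf.** The parabolic induction $\operatorname{Ind}F'$ is a direct sum of shifted character sheaves [LTVX, Remark 1.7], supported over $q(\mathfrak d)$. We claim that, for one of the chosen $F'$, some summand $F$ lies in the series of $(\mathfrak d,B)$. By (2.1), it suffices to find $B$ in the restriction of $\operatorname{Ind}F'$ to $t+V_M^{\rm nil}$, where $t\in\mathfrak d^\circ$.

This restriction is a proper direct image from the space of pairs $(g\mathsf P_0,n)$ with $g^{-1}t$ and $g^{-1}n$ in $\operatorname{Lie}\mathsf P$. The subset $K_M\mathsf P_0/\mathsf P_0$ of $\{g\mathsf P_0:g^{-1}t\in\operatorname{Lie}\mathsf P\}$ is projective, hence closed. It is also open, because the tangent spaces agree: $t$ is semisimple and fixed by $\lambda$.

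So the restriction contains, as a direct summand, a shift of the induction of $\widetilde C$ from $K_M\cap\mathsf P_0$ to $K_M$. (In the first case, $\widetilde C=C$.) By transitivity of induction, these summands together contain every constituent of the induction of $B_0$ from $K_M^\circ$ to $K_M$. One of these constituents is $B$. This proves the claim.

**Comparison of multiplicities.** On $V\cap\operatorname{Lie}\mathsf P$, the function $\varphi$ is pulled back from $V'$. So induction commutes with twisting by $\varphi^*\mathcal L_v$. Being a smooth pullback followed by a proper direct image, it also commutes with nearby cycles and with $\varepsilon$.

Suppose that $\varepsilon^n$ factors through an admissible sheaf on the unipotent nearby cycles of $F'(v)$. Since induction preserves admissibility, the same is true for $F(v)$. Hence $a(F,v)\le a(F',v)$. Both sides sum to $D$, so
$$a(F,v)=a(F',v)\quad\text{for all }v .$$
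Together with (7.1), this proves (3).

Finally, suppose $a(F,v)>0$. Then $F'(v)$ is a character sheaf, and a shift of $F(v)$ is a summand of the semisimple complex $\operatorname{Ind}F'(v)$. Parabolic induction preserves Lusztig–Yun cuspidal supports, because its composite with a spiral induction is a spiral induction [Li2, §2]. So $r(F(v))=r(F'(v))$ and $r(B)=r(C)$.

It remains to check that $a(F',v)=1+r(F'(v))-r(C)$. In the first case both sides equal $1$. In the second case this is Proposition 7.2. This proves (1). ∎
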